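\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[The first eigenvalue of hyperbolic surfaces]{The largest first eigenvalue of a closed orientable hyperbolic surface.\\ The Bolza surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Bolza surface is the unique maximizer of the first eigenvalue of the Laplacian among all closed orientable hyperbolic surfaces. This settles a conjecture of Strohmaier and Uski.

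A surface whose first eigenvalue is at least that of the Bolza surface has genus two, and two Rankin--Cohen brackets of its holomorphic forms almost vanish. Invariant theory then places it in an explicit neighborhood of the Bolza surface in Teichm\"uller space, where we conclude by means of harmonic maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $ds^2$ be a metric on a closed orientable surface $\Sigma$ of genus $\gamma$, and let $\lambda_1$ be the first positive eigenvalue of its Laplacian. The inequality of Yang and Yau \cite{yy} reads
\begin{equation}\label{yy}
\lambda_1(ds^2)\operatorname{Area}(ds^2)\le 8\pi\Big[\frac{\gamma+3}{2}\Big].
\end{equation}
The left-hand side attains its supremum in every genus if conical singularities are allowed, Karpukhin, Petrides and Stern \cite{kps}. The maximum is known for $\gamma=0$, Hersch \cite{hersch}, for $\gamma=1$, Nadirashvili \cite{nadir}, and for $\gamma=2$, Nayatani and Shoda \cite{ns}, see also \cite{jlnnp}. In each case it is attained on the most symmetric Riemann surface of that genus. For $\gamma=2$ this is the {\it Bolza surface}
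\[
\B:\quad w^2=z(z^4+1).
\]
Recently, Ros \cite{ros} constructed minimal immersions by first eigenfunctions for several families of surfaces with large automorphism group. He proposed the one of the Klein quartic as the maximizer for $\gamma=3$.

\vspace{.1cm}

For $\gamma\ge2$, the same question can be asked among {\it hyperbolic} metrics, those of curvature $-1$. The Bolza surface and the Klein quartic are again the expected solutions in genus two and three, but the maximum has not been determined in any genus.

Jenni \cite{jenni} showed that $3.83<\lambda_1(\B)<3.85$ for the hyperbolic metric, while \eqref{yy} gives $\lambda_1\le4$ in genus two. Strohmaier and Uski \cite{su} computed $\lambda_1(\B)=3.8388872588\ldots$ and conjectured that this is the largest value in genus two. Using the conformal bootstrap, Kravchuk, Maz\'a\v{c} and Pal \cite{kmp} and Bonifacio \cite{bon} lowered the upper bound to $3.8388977$. Radcliffe \cite{rad} has given evidence that bounds of this kind are close to, but different from, the true maxima. The conjecture, including uniqueness, is discussed in the survey of Petri \cite{petri}. In this paper we prove it.

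\begin{theorem}\label{main}
Every closed orientable hyperbolic surface $\Sigma$ satisfies
\[
\lambda_1(\Sigma)\le\lambda_1(\B)=3.838887\ldots,
\]
and equality holds if and only if $\Sigma$ is isometric to the Bolza surface.
\end{theorem}

In genus two we obtain a stronger statement. The quotient of $\Sigma$ by its hyperelliptic involution is a hyperbolic sphere with six cone points of angle $\pi$, and every such sphere arises in this way. Its first eigenvalue $\lambda_1^+(\Sigma)$ is at least $\lambda_1(\Sigma)$.

\begin{theorem}\label{even}
Every hyperbolic surface $\Sigma$ of genus two satisfies $\lambda_1^+(\Sigma)\le\lambda_1(\B)$, with equality if and only if $\Sigma$ is isometric to $\B$. Thus, among hyperbolic spheres with six cone points of angle $\pi$, the first eigenvalue is largest exactly when the points are, up to a M\"obius transformation, the vertices of a regular octahedron.
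\end{theorem}

The proof has a global part and a local part. In Section 2 we use the identities of \cite{kmp,bon} to show that $\lambda_1^+(\Sigma)\ge\lambda_1(\B)$ forces the third and fifth Rankin--Cohen brackets of the holomorphic $1$-forms to be small. In Section 3 we prove that these two brackets control the fourth transvectant of the binary sextic which defines $\Sigma$. This covariant vanishes for the octahedron, and we deduce that the periods of $\Sigma$ are close to those of $\B$. In Sections 4 and 5 we prove that $\B$ is the strict maximum on an explicit ball of Teichm\"uller space. In Section 6 we check that $\Sigma$ lies in this ball.

We need the following part of the spectrum of $\B$, obtained by Strohmaier and Uski with their algorithm with rigorous error bounds; see also \cite{stroh}.

\begin{theorem}[\cite{su}]\label{spec}
The eigenvalues of the Bolza surface, repeated according to multiplicity, satisfy
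\[
\lambda_1,\lambda_2,\lambda_3\in[3.838887,\,3.838888],\qquad
\lambda_4,\dots,\lambda_7\in[5.35,\,5.36],
\]
\[
\lambda_8,\lambda_9\in[8.24,\,8.25],\qquad \lambda_{10}\ge14.7 .
\]
\end{theorem}

This is the only computer-assisted result that we quote. The other numbers below come from explicit finite calculations.

\section{Holomorphic differentials and the spectrum}

Let $\Sigma$ be a hyperbolic surface of genus two. We write $\int f=\frac1{4\pi}\int_\Sigma f\,dA$ for the mean value, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ for the corresponding $L^2$ product and norm. The Laplacian $\Delta$ is taken nonnegative. {\it Even} and {\it odd} refer to the hyperelliptic involution. The space $\HH$ of holomorphic $1$-forms is odd, and the space $\operatorname{Sym}^2\HH$ of holomorphic quadratic differentials is even.

Let $\A_n$ be the space of smooth $n$-differentials. The metric identifies $\overline{\A_n}$ with $\A_{-n}$. In a Poincar\'e disk coordinate $\zeta$, we write an element of $\A_n$ as $f\,(2d\zeta)^n$, so that its length at $\zeta=0$ is $|f(0)|$. Let $D:\A_n\to\A_{n+1}$ and $\bar D:\A_n\to\A_{n-1}$ be the covariant derivatives which act on $f$ as $\partial_\zeta$ and $\partial_{\bar\zeta}$ at $\zeta=0$. Then
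\[
D^*=-\bar D,\qquad \bar DD=D\bar D-2n\ \text{ on }\A_n,\qquad \Delta=-\bar DD\ \text{ on }\A_0 .
\]
For a holomorphic differential, $D^k$ is the ordinary $k$-th derivative at $\zeta=0$. For a function $f$ and $\omega\in\HH$, induction gives
\begin{equation}\label{ladder}
-\bar DD^kf=D^{k-1}\big(\Delta+k(k-1)\big)f,\qquad -\bar DD^k\omega=k(k+1)D^{k-1}\omega .
\end{equation}
In particular, $(D^k)^*D^k=Q_k(\Delta)$ on functions, where $Q_k(\xi)=\prod_{j=0}^{k-1}\big(\xi+j(j+1)\big)$.

\subsection{Rankin--Cohen brackets.}
Let $(a)_k=a(a+1)\cdots(a+k-1)$, and let
\[
p_{mk}=(-1)^k\binom mk\frac{(m+3)_k}{(k+1)!}
\]
be the coefficients of the polynomial ${}_2F_1(-m,m+3;2;\cdot)$. The {\it $m$-th bracket} of $\omega,\eta\in\HH$ is
\begin{align*}
[\omega,\eta]_m&=\frac1{m+1}\sum_{k=0}^m(-1)^k\binom{m+1}{k}\binom{m+1}{k+1}D^{m-k}\omega\,D^k\eta\\
&=\sum_{k=0}^m p_{mk}\,D^{m-k}(\omega\,D^k\eta).
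\end{align*}
The two expressions agree by Pfaff's transformation of the hypergeometric function. The bracket is a holomorphic $(m+2)$-differential, see Zagier \cite{zagier}, and $[\eta,\omega]_m=(-1)^m[\omega,\eta]_m$. We introduce the polynomials
\[
P_m(\xi)=\sum_{k=0}^m\frac{p_{mk}}{k!\,(k+1)!}\,Q_k(\xi).
\]
For instance, $P_0=1$, $P_1=1-\xi$ and $P_3=1-\frac{13}6\xi+\frac{35}{36}\xi^2-\frac7{72}\xi^3$.

For a basis $x,y$ of $\HH$ we put $W_m=[y,x]_m$. When the basis is orthonormal, we also put
\[
B=\tfrac12(|x|^2+|y|^2)=1+b,\qquad
\Phi=\big(\tfrac12(|x|^2-|y|^2),\ \re x\bar y,\ \im x\bar y\big),
\]
and $\tau_m=\langle P_m(\Delta)B,B\rangle$. Both $b$ and $\Phi$ are even and have mean zero.

The next lemma is a form of the bootstrap equations of \cite{kmp,bon}. Their connection with Rankin--Cohen brackets is also used in \cite{rad}.

\begin{lemma}\label{crossing}
For an orthonormal basis $x,y$ we have:
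\begin{itemize}
\item[i)] $\langle P_m(\Delta)\Phi,\Phi\rangle$ equals $\tau_m$ if $m$ is even and $-3\tau_m$ if $m$ is odd.
\item[ii)] If $m$ is odd, then $\|W_m\|^2=2\,m!\,(m+3)_m\,\tau_m$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_4\in\HH$. Integrating by parts and using \eqref{ladder},
\begin{align*}
\langle D^{m-k}(\omega_4D^k\omega_1),\omega_2D^m\omega_3\rangle
&=\frac{m!(m+1)!}{k!(k+1)!}\,\langle\omega_4D^k\omega_1,\omega_2D^k\omega_3\rangle\\
&=\frac{m!(m+1)!}{k!(k+1)!}\,\langle Q_k(\Delta)(\omega_1\bar\omega_2),\omega_3\bar\omega_4\rangle .
\end{align*}
A holomorphic differential is orthogonal to the image of $D$, and $[\omega_2,\omega_3]_m$ equals $p_{mm}\omega_2D^m\omega_3$ modulo this image. Therefore
\[
\langle[\omega_4,\omega_1]_m,[\omega_2,\omega_3]_m\rangle
=(-1)^m\,m!\,(m+3)_m\,\langle P_m(\Delta)(\omega_1\bar\omega_2),\omega_3\bar\omega_4\rangle .
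\]
Let $E=\sum\|[\omega,\eta]_m\|^2/(m!\,(m+3)_m)$, where $\omega,\eta$ run through $\{x,y\}$. Summing the identity over $\omega_1=\omega_2$ and $\omega_3=\omega_4$ in $\{x,y\}$ gives $4\tau_m=E$. Summing it over $\omega_1=\omega_3$ and $\omega_2=\omega_4$ gives $2\tau_m+2\langle P_m(\Delta)\Phi,\Phi\rangle=(-1)^mE$. Both statements follow.
\end{proof}

\subsection{Surfaces with large first eigenvalue.}
From here to the end of Section 3 we assume that
\begin{equation}\label{hyp}
\lambda_1^+(\Sigma)\ge3.838887 .
\end{equation}

\begin{theorem}\label{small}
Under the hypothesis \eqref{hyp},
\[
\tau_3+\tau_5\le0.001913,\qquad \|b\|^2\le0.00152,\qquad\|\Delta b\|^2\le0.767 .
\]
If, moreover, $b$ is orthogonal to the eigenfunctions with eigenvalue less than $14.7$, then $\|(\Delta-23.08)b\|\le0.0231$.
\end{theorem}

\begin{proof}
Consider the following polynomial of degree $11$, in which the decimals are exact:
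\begin{multline*}
A(\xi)=(\xi-3.838887)\,(\xi^2+41.9\,\xi+161.8)\\
\times\Big[(\xi-18.66)\Big(1-\frac\xi{40}\Big)\Big(1-\frac\xi{70}\Big)\Big(1-\frac\xi{140}\Big)\Big]^2 .
\end{multline*}
Write $A=-\sum c_mP_m$ and define
\[
S=\sum_{m\text{ even}}c_mP_m-3\sum_{m\text{ odd}}c_mP_m-6653.4\,(P_3+P_5).
\]
By Lemma \ref{crossing} i),
\begin{equation}\label{sumrule}
\langle A(\Delta)\Phi,\Phi\rangle+\langle S(\Delta)b,b\rangle+6653.4\,(\tau_3+\tau_5)=-S(0).
\end{equation}
The $c_m$ are rational numbers, conveniently computed from the recurrence
\[
(m+3)P_{m+1}=(2m+3)\Big(1-\frac{2\xi}{(m+1)(m+2)}\Big)P_m-mP_{m-1}.
\]
In the next displays $23.08$ and $0.81$ are exact, and the other coefficients are correct to one unit in the last place shown.
\[
\begin{array}{c|r@{\qquad}c|r@{\qquad}c|r}
m&c_m&m&c_m&m&c_m\\ \hline
0&163977.4&4&-2758.999&8&7.59136\\
1&55804.21&5&-1133.132&9&9.30398\\
2&4627.184&6&-326.5292&10&3.41964\\
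3&-3882.981&7&-52.66549&11&0.59818
\end{array}
\]
Euclidean division gives
\[
S(\xi)=\xi\,(\xi-23.08)^2\,R(\xi/100)+\big(2.17\,\xi^2-44.4\,\xi-12.725\big),
\]
where
\begin{multline*}
R(t)=(t-0.81)^2\big(586+3223\,t+86931\,t^2+194256\,t^3\\
+369470\,t^4-13185\,t^5+195231\,t^6\big)+569\,t-73 .
\end{multline*}

We have $R\ge300$ on $[0.038,0.147]$. We also have $100\,tR(t)\ge24100$ for $t\ge0.147$. Indeed, the terms in $t^5$ and $t^6$ have positive sum and can be dropped, and then:
\begin{itemize}
\item[$\cdot$] On $[0.147,0.27]$ each function $t^j(t-0.81)^2$, $j\ge1$, is increasing, so it suffices to evaluate at $0.147$.
\item[$\cdot$] On $[0.27,0.72]$ the term $86931\,t^2$ alone gives the bound.
\item[$\cdot$] For $t\ge0.72$ the linear part $569\,t-73$ alone gives it.
\end{itemize}
The quadratic remainder in $S$ is at least $-250$, and it is positive for $\xi\ge21$. Hence
\begin{equation}\label{Spos}
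S\ge3\cdot10^5\ \text{ on }[3.8,14.7],\qquad S\ge24000\,(\xi-23.08)^2\ \text{ on }[14.7,\infty).
\end{equation}
By \eqref{hyp} and Lemma \ref{crossing} ii), the three terms on the left of \eqref{sumrule} are nonnegative. So each is at most $12.726$. This proves the bound on $\tau_3+\tau_5$ and the last assertion.

Next, $-\langle P_3(\Delta)b,b\rangle=1-\tau_3\le1$. On $[3.8,\infty)$ the function $-P_3$ is convex and larger than $-3$. At $23.08$ its value exceeds $726.4$ and its slope lies between $0$ and $112.7$. Thus \eqref{Spos} gives $-P_3+S/250\ge693$ on $[3.8,\infty)$, and $693\|b\|^2\le1.051$. Finally, the inequality $2.4\,\xi^2\le553-P_3(\xi)$, valid for $\xi\ge0$, gives the bound on $\|\Delta b\|^2$.
\end{proof}

\section{The binary sextic}

For a binary form $f=\sum f_kx^{n-k}y^k$, let $\|f\|_*^2=\sum|f_k|^2/\binom nk$. This is its squared norm as a symmetric tensor. Let $|f|_S$ be the modulus of $f$ at unit vectors of $\C^2$, viewed as a function on $S^2$. If $\sigma$ is the round probability measure, then $\int|f|_S^2\,d\sigma=\|f\|_*^2/(n+1)$. The {\it transvectants} of two forms of degrees $m$ and $n$ are
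\[
(f,g)_k=\frac{(m-k)!\,(n-k)!}{m!\,n!}\sum_{j=0}^k(-1)^j\binom kj\,\partial_x^{k-j}\partial_y^jf\ \partial_x^j\partial_y^{k-j}g .
\]
They are obtained by contracting $k$ pairs of indices and symmetrizing. Therefore $\|(f,g)_k\|_*\le\|f\|_*\|g\|_*$ for all $k\ge0$.

\subsection{Brackets and covariants.}
Let $x,y$ be any basis of $\HH$. The Wronskian $W_1=xDy-yDx$ has simple zeros at the six Weierstrass points and no others. In a Poincar\'e coordinate centered at one of them, the coefficients of $x$ and $y$ are series in $\zeta^2$, so $W_3$ and $W_5$ vanish there too. An even holomorphic differential of even degree is a polynomial in $x,y$. Hence there are binary forms $F,q,r$ of degrees $6,2,4$ such that
\[
W_1^2=F(x,y),\qquad W_3=q(x,y)\,W_1,\qquad W_5=r(x,y)\,W_1 .
\]
If $\Sigma$ is given by an equation $w^2=F(z,1)$, then this $F$ is the sextic of the basis
\begin{equation}\label{basis}
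x=2z\,dz/w,\qquad y=2\,dz/w .
\end{equation}
Let $I=\frac12(F,F)_4$. It is classical that, among sextics with distinct roots, $I=0$ characterizes the octahedral ones. The following identity makes this covariant accessible from the spectrum.

\begin{lemma}\label{identity}
$\displaystyle r=-198\,I+\frac{21}5\,(F,q)_2+\frac{84}{25}\,q^2$.
\end{lemma}

\begin{proof}
Under a change of basis each $W_m$ is multiplied by the determinant. It follows that the four terms, viewed as quartic differentials, do not depend on the basis. A binary quartic with six distinct zeros vanishes, so it suffices to prove the identity at each Weierstrass point. There we choose the basis so that
\[
x=1+\alpha\zeta^4+O(\zeta^6),\qquad y=\zeta^2+\beta\zeta^4+c\,\zeta^6+O(\zeta^8).
\]
We compute
\begin{align*}
W_1&=2\zeta+4\beta\zeta^3+(6c-2\alpha)\zeta^5+\cdots,\\
W_3&=xy'''-6x'y''+6x''y'-x'''y=24\beta\zeta+(120c+72\alpha)\zeta^3+\cdots,\\
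W_5&=xy^{(5)}-15x'y^{(4)}+50x''y'''-50x'''y''+15x^{(4)}y'-x^{(5)}y\\
&=(720c-1680\alpha)\zeta+\cdots .
\end{align*}
The first coefficients of $F,q,r$ are therefore
\begin{gather*}
F_0=0,\quad F_1=4,\quad F_2=12\beta,\quad F_3=20c-28\alpha-8\beta^2,\\
q_0=12\beta,\quad q_1=60c+36\alpha-24\beta^2,\quad r_0=360c-840\alpha .
\end{gather*}
At $(x,y)=(1,0)$ we have $I=F_2^2/75-F_1F_3/30$ and $(F,q)_2=F_2q_0/15-F_1q_1/6$. Substituting the coefficients gives the identity.
\end{proof}

\begin{lemma}\label{Ibound}
Suppose that the Gram matrix of $x,y$ is at least $h$ times the identity, where $h>0$ and $h\|F\|_*\le3.3$. Then $\N:=30\|I\|_*\le9/h^2$.
\end{lemma}

\begin{proof}
We first work with an orthonormal basis, and denote the norms of $q$ and $r$ in such a basis by $\|q\|_\Sigma$ and $\|r\|_\Sigma$. Pull back $\sigma$ by the hyperelliptic map $\Phi/B:\Sigma\to S^2$ and normalize it to have mass one. Its density $J$ with respect to $dA/4\pi$ is
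\begin{equation}\label{J}
J=\frac{|W_1|^2}{8B^2}=1-\frac12\Delta\log B .
\end{equation}
Put $g(t)=(1-t^6)_+^2$ and $\Gamma(t)=\int_1^t6u^4(1-u^6)_+\,du$, so that $\Gamma'=-g'/2t$. We have
\[
g(t)+9\,\Gamma(t)^2\le36(1-t)^2\qquad\text{for }t\ge0 .
\]
Indeed, on $[0,1]$ the left-hand side divided by $(1-t)^2$ is a polynomial with value $36$ at $t=1$, and its interior maximum, near $t=0.84$, is less than $35.6$. From \eqref{J} and Theorem \ref{small},
\[
\int g(B)\,d\sigma=\int g(B)+\int\Gamma(B)\,\Delta b\le36\|b\|^2+\frac1{36}\|\Delta b\|^2\le0.276^2 .
\]
If $f$ is a form of degree $n\le4$, then $B^{n+2}\ge1-\sqrt{g(B)}$ and $\int|f|_S^4\,d\sigma\le\|f\|_*^4/(2n+1)$. By \eqref{J} and the Cauchy--Schwarz inequality,
\[
\|f(x,y)W_1\|^2=2^{n+3}\int|f|_S^2\,B^{n+2}\,d\sigma\ge2^{n+3}\Big(\frac1{n+1}-\frac{0.276}{\sqrt{2n+1}}\Big)\|f\|_*^2 .
\]
Lemma \ref{crossing} gives $\|W_3\|^2=4032\,\tau_3$ and $\|W_5\|^2=22809600\,\tau_5$. Hence
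\[
\|q\|_\Sigma^2\le610\,\tau_3\le1.081^2,\qquad\|r\|_\Sigma^2\le1650000\,\tau_5 .
\]

In the basis of the statement, $\|q\|_*\le\|q\|_\Sigma/h$ and $\|r\|_*\le\|r\|_\Sigma/h^2$. So Lemma \ref{identity} and Theorem \ref{small} give
\[
198\,h^2\|I\|_*\le\|r\|_\Sigma+17.5\,\|q\|_\Sigma\le\sqrt{0.001913\,(1650000+610\cdot17.5^2)}<59.3 .\qedhere
\]
\end{proof}

\subsection{A normal form.}

\begin{lemma}\label{normal}
The surface $\Sigma$ has an equation
\begin{equation}\label{eqn}
w^2=z\,(z^4+a_1z^3+a_2z^2+a_3z+1),
\end{equation}
with $\alpha:=\big(|a_1|^2+2|a_2|^2+|a_3|^2\big)^{1/2}\le2/3$.
\end{lemma}

\begin{proof}
Take any equation $w^2=F(z,1)=z^5+a_1z^4+\dots+a_5$, with the basis \eqref{basis}. Computing $I$ and discarding its middle coefficient, we get
\begin{multline}\label{Icoef}
\N^2\ge\big|a_2-\tfrac25a_1^2\big|^2+\big|a_3-\tfrac15a_1a_2\big|^2\\
+\big|a_1a_4-\tfrac15a_2a_3-5a_5\big|^2+\big|a_2a_4-\tfrac25a_3^2-2a_1a_5\big|^2 .
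\end{multline}
If $\ell$ is a linear form with $\|\ell\|_*=1$, then $2|\ell|_S^2\,d\sigma$ is a probability measure. By H\"older's inequality,
\begin{equation}\label{hodge}
\|\ell(x,y)\|^2=\int\frac{2|\ell|_S^2}{|F|_S}\,d\sigma\ge M^{-1/2},\qquad M=\max_\ell\int2|\ell|_S^2\,|F|_S^2\,d\sigma .
\end{equation}
Since $\frac17\|F\|_*^2\le M\le\frac27\|F\|_*^2$, Lemma \ref{Ibound} applies with $h=M^{-1/2}$ and gives $\N\le9M$. Integrating monomials, we also find
\begin{equation}\label{M}
21M\le3\|F\|_*^2+\frac34\Big|\sum_k\frac{(3-k)|F_k|^2}{\binom6k}\Big|+\frac{21}4\sum_k\frac{|F_kF_{k+1}|}{\binom7{k+1}} .
\end{equation}

{\bf Step 1.} Translate and rescale $z$ so that $a_1=0$ and $\|F\|_*^2=1/3$, that is,
\[
0.3|a_2|^2+0.4|a_3|^2+|a_4|^2+6|a_5|^2=1 .
\]
Then $\N\le6/7$. By \eqref{Icoef}, $|a_2|^2+|a_3|^2+|5a_5+\frac15a_2a_3|^2\le\N^2$, and this implies $|a_5|\le\N/5$. Now \eqref{M} gives $\N\le\frac37(1+0.4\,\N+0.15\,\N^2)$, whence $\N\le0.55$. Thus
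\[
|a_2|^2+|a_3|^2\le0.55^2,\qquad|a_5|\le0.11,\qquad|a_4|\ge0.897 .
\]
By Rouch\'e's theorem $F(z,1)$ has a root in $|z|<0.14$. After we move this root to the origin, the new coefficients satisfy
\[
|a_1|\le0.7,\qquad|a_2|\le0.75,\qquad|a_3|\le0.81,\qquad|a_4|\ge0.7 .
\]
Rescaling $z$ to make $a_4=1$, we obtain \eqref{eqn} with $\alpha<2$.

\vspace{.1cm}

{\bf Step 2.} For this equation, pair the four quantities in \eqref{Icoef} with the vector $(a_2,a_3,a_1,a_2)$. We get
\[
\alpha\N\ge\alpha^2-\tfrac35|a_2|\big(|a_1|^2+|a_3|^2\big)\ge\alpha^2-\alpha^3/6,
\]
that is,
\begin{equation}\label{Nlow}
\N\ge\alpha-\alpha^2/6 .
\end{equation}
On the other hand, \eqref{M} gives $\N\le\frac37(1+0.354\,\alpha+0.325\,\alpha^2)$. The two inequalities are incompatible for $2/3\le\alpha\le2$.
\end{proof}

\subsection{Periods.}

\begin{theorem}\label{periods}
Under the hypothesis \eqref{hyp}, there is a path in Teichm\"uller space from $\B$ to $\Sigma$, suitably marked, with the following property. For each surface on the path, the cohomology classes of the holomorphic $1$-forms make up the graph of a linear map $T:\HH(\B)\to\overline{\HH(\B)}$ whose Hilbert--Schmidt norm is less than $0.043$.
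\end{theorem}

\begin{proof}
Write the right-hand side of \eqref{eqn} as $z(1+z^4)(1+\varepsilon(z))$. On the four rays $z=i^kt$, $t>0$,
\begin{equation}\label{eps}
|\varepsilon|^2\le\alpha^2\,\frac{t^2+t^4/2+t^6}{(1+t^4)^2}\le\frac58\,\alpha^2<1 .
\end{equation}
When $(a_1,a_2,a_3)$ is scaled down to zero, each quadrant therefore keeps exactly one root. This defines the path.

The rays lift to four closed curves, which vary continuously along the path. Let $x_0,y_0$ be the basis \eqref{basis} on $\B$. The periods of $y_0,x_0,\bar x_0,\bar y_0$ on the $k$-th curve are $c\,e^{\pi ik/4}\,i^{nk}$ with $n=0,1,2,3$ respectively, where $c>0$ is a constant. In particular, a class in $H^1(\B,\C)$ is determined by its four periods. The periods of $y$ are
\[
c\,e^{\pi ik/4}\,\mathbb E\big[(1+\varepsilon(i^kt))^{-1/2}\big],
\]
where $\mathbb E$ is the average on $(0,\infty)$ with weight $(t+t^5)^{-1/2}$.

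Put
\[
\kappa=\frac{2\,\Gamma(5/8)\Gamma(7/8)}{\Gamma(1/8)\Gamma(3/8)}=0.17505\ldots,
\]
where now $\Gamma$ is Euler's function. By the beta integral,
\begin{align*}
\mathbb E\big[t^n/(1+t^4)\big]&=\tfrac14,\ \kappa,\ \kappa&&(n=1,2,3),\\
\mathbb E\big[t^n/(1+t^4)^2\big]&=\tfrac7{12}\kappa,\ \tfrac5{12}\kappa,\ \tfrac1{16},\ \tfrac1{16},\ \tfrac5{12}\kappa&&(n=2,\dots,6).
\end{align*}
The forms $x_0,y_0$ are orthogonal, and the complex beta integral applied to \eqref{hodge} gives $\|x_0\|^2=\|y_0\|^2=1/\kappa$. Expanding $(1+\varepsilon)^{-1/2}$ to second order, we obtain in cohomology
\begin{align*}
y={}&\big(1+\tfrac3{128}(a_2^2+2a_1a_3)\big)\,y_0+\big(-\tfrac18a_3+\tfrac3{64}a_1a_2\big)\,x_0\\
&-\tfrac\kappa2\big(a_2-\tfrac7{16}a_3^2-\tfrac5{16}a_1^2\big)\,\bar x_0-\tfrac\kappa2\big(a_1-\tfrac58a_2a_3\big)\,\bar y_0+\text{remainder}.
\end{align*}
The substitution $t\mapsto1/t$ gives the same formula for $x$, with $a_1\leftrightarrow a_3$ and $x_0\leftrightarrow y_0$. The tail of the binomial series is at most $\frac5{16}|\varepsilon|^3/(1-|\varepsilon|)$, and $\mathbb E|\varepsilon|^2\le(\kappa+\frac1{32})\alpha^2$ by \eqref{eps}. By Parseval's identity, the eight coefficients of the two remainders form a vector of length at most
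\[
\rho=\frac{0.073\,\alpha^3}{1-0.8\,\alpha}.
\]

Write $\binom yx=\mathsf A\binom{y_0}{x_0}+\mathsf B\binom{\bar y_0}{\bar x_0}$ with $2\times2$ matrices $\mathsf A,\mathsf B$. By the formulas above, the Hermitian part of $\mathsf A$ is at least $\mathsf a$ and the Hilbert--Schmidt norm of $\mathsf B$ is at most $\mathsf b$, where
\[
\mathsf a=1-0.089\,\alpha-0.036\,\alpha^2-\rho,\qquad\mathsf b=0.0876\,(\alpha+0.54\,\alpha^2)+\rho .
\]
The squared norm of a holomorphic form $\omega$ is $\frac i{8\pi}\int_\Sigma\omega\wedge\bar\omega$, which depends only on its class. Hence the Gram matrix of $x,y$ is at least $h=(\mathsf a^2-\mathsf b^2)/\kappa$. As $3\|F\|_*^2\le1+\alpha^2/5$, we have $h\|F\|_*\le1/(\sqrt3\,\kappa)<3.3$. Lemma \ref{Ibound} and \eqref{Nlow} give
\[
(\alpha-\alpha^2/6)\,(\mathsf a^2-\mathsf b^2)^2\le9\kappa^2<0.276 .
\]
On $[0,2/3]$ the first factor increases with $\alpha$ and the second decreases. So each upper bound for $\alpha$ produces a better one:
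\[
\begin{array}{c|ccccc}
\alpha\le&2/3&0.54&0.42&0.37&0.352\\ \hline
(\mathsf a^2-\mathsf b^2)^2\ge&0.570&0.708&0.802&0.834&
\end{array}
\]
Thus $\alpha\le0.352$ for $\Sigma$, and hence along the whole path. The matrix of $T$ is $\mathsf A^{-1}\mathsf B$, and its Hilbert--Schmidt norm is at most $\mathsf b/\mathsf a<0.043$.
\end{proof}

\section{First eigenfunctions of the Bolza surface}

In this section and the next one, all operators and integrals refer to $\B$, and we write $\lambda=\lambda_1(\B)$.

\subsection{The isometry group.}
The full isometry group $G$ of $\B$ has order $96$. It is generated by the reflections in a triangle with angles $\pi/2,\pi/3,\pi/8$. Through the hyperelliptic map $\Phi/B$ it acts on $S^2$ as the full group of the octahedron. Let $\iota\in G$ be a lift of the antipodal map. The preimage in $G$ of the tetrahedral group $A_4$ acts on $\HH$ as the binary tetrahedral group. It contains a quaternion group whose center is generated by the hyperelliptic involution. {\it Invariant} will mean $G$-invariant.

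It follows that the holomorphic quadratic differentials have an orthonormal basis $\phi_1,\phi_2,\phi_3$, on which $A_4$ acts by cyclic permutations and changes of two signs, such that
\begin{equation}\label{conic}
\phi_1^2+\phi_2^2+\phi_3^2=0 .
\end{equation}
The antilinear map $\phi\mapsto\overline{\iota^*\phi}$ commutes with $A_4$. After multiplying the basis by a unit complex number, we may assume that it fixes each $\phi_j$.

Put $\beta=B^2/\|B\|^2$. By Schur's lemma, the $L^2$ norm on $\operatorname{Sym}^2\HH$ is proportional to the tensor norm $\|\cdot\|_*$ given by an orthonormal basis of $\HH$. Taking traces, and using Schur's lemma once more, we get
\begin{equation}\label{schur}
\|\phi\|^2=\tfrac43\|B\|^2\|\phi\|_*^2,\qquad\sum_j|\phi_j|^2=3\beta,\qquad\int|\phi|^2f=\|\phi\|^2\int\beta f
\end{equation}
for every holomorphic quadratic differential $\phi$ and every invariant function $f$.

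\begin{lemma}\label{Bbounds}
We have $\beta\le1.2516$, \ $|b|\le0.13$ and $\|\beta-1\|\le0.0831$. In particular, $|\phi|\le\sqrt{3\beta}\,\|\phi\|\le1.94\,\|\phi\|$.
\end{lemma}

\begin{proof}
The systole of $\B$ is $2\operatorname{arccosh}(1+\sqrt2)$, \cite{jenni}. So the disk $|\zeta|^2<\sqrt2-1$ around any point $p$ is embedded. As in Teo \cite{teo}, the mean value inequality on this disk gives
\[
\|\phi\|^2\ge\tfrac13\big(1-(2-\sqrt2)^3\big)|\phi(p)|^2 .
\]
Hence $\beta\le1.2516$. Theorem \ref{small} applies to $\B$, and so $B\le1.12$.

For the lower bound, let $\nu$ be the image of $dA/4\pi$ on $S^2$. By \eqref{J}, the spherical Laplacian of $\log B$ is $d\nu/d\sigma-1$. The measure $\nu$ has octahedral symmetry, so it is antipodal and $\int(p\cdot p')^2\,d\nu(p')=1/3$ for every $p\in S^2$. Green's formula and Jensen's inequality give
\begin{align*}
\int\log B\,d\sigma-\log B(p)&=1+\int\log\frac{1-p\cdot p'}2\,d\nu(p')\\
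&=1+\frac12\int\log\frac{1-(p\cdot p')^2}4\,d\nu(p')\le1-\frac12\log6<0.1042 .
\end{align*}
Suppose that $\min B\le0.87$. For $B\le1.12$ we have $B^2\le0.87^2+2\log_+(B/0.87)$, so that $\int B^2d\sigma\le0.9653$. But \eqref{J} and Theorem \ref{small} give
\[
\int B^2\,d\sigma=\|B\|^2-\langle\Delta b,b\rangle\ge1-\|b\|\,\|\Delta b\|>0.9658,
\]
a contradiction. Finally, $\|\beta-1\|\le\|2b+b^2\|\le2.13\,\|b\|\le0.0831$.
\end{proof}

By Lemma \ref{crossing}, the Rayleigh quotient of $\Phi$ is $1+3\tau_1/\tau_0\le4<\lambda_4$. The components of $\Phi$ span an irreducible representation of $G$, which therefore projects isomorphically onto the span of the first three nonconstant eigenfunctions. Thus $\lambda$ has multiplicity three. Its eigenfunctions are even, so $\lambda_1^+(\B)=\lambda$, and they change sign under $\iota$.

Let $U=(u_1,u_2,u_3)$ be an orthogonal basis of first eigenfunctions with $\|u_j\|^2=1/3$. The functions $e_k=|D^kU|^2$ are invariant, and $\int e_k=Q_k(\lambda)$. For $k=0,1,2,3$ these means are
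\[
1,\qquad3.83888\ldots,\qquad22.4148\ldots,\qquad220.53\ldots
\]
From \eqref{ladder} we obtain
\begin{equation}\label{rec}
\begin{aligned}
\Delta e_0&=2\lambda e_0-2e_1,\\
\Delta e_k&=2(\lambda+k^2)e_k-e_{k+1}-\big(\lambda+k(k-1)\big)^2e_{k-1}\qquad(k\ge1).
\end{aligned}
\end{equation}

\begin{lemma}\label{gaps}
The positive spectrum of $\Delta$ is contained
\begin{itemize}
\item[i)] in $\{\lambda\}\cup[8.24,8.25]\cup[14.7,\infty)$ on even functions,
\item[ii)] in $[5.35,5.36]\cup[14.7,\infty)$ on odd functions,
\item[iii)] in $[14.7,\infty)$ on invariant functions.
\end{itemize}
\end{lemma}

\begin{proof}
The odd part of a real eigenspace is a module over the quaternions, so its dimension is a multiple of four. With Theorem \ref{spec} this gives ii). The components of $(x\bar DU,y\bar DU)$, with $x,y$ orthonormal, are odd functions. Their Rayleigh quotient is $\int Be_2/\int Be_1$, which is less than $8$ by Lemma \ref{Bbounds}. So the eigenfunctions of $\lambda_4,\dots,\lambda_7$ are all odd, and i) follows.

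An invariant eigenfunction is a Neumann eigenfunction of the fundamental triangle. The hypotenuse $l$ satisfies $\cosh l=\cot\frac\pi3\cot\frac\pi8$. In the Klein model centered at its midpoint, the triangle is a convex subset of the disk of radius $\varrho=\tanh(l/2)$, and $\varrho^2<0.165$. There the hyperbolic Dirichlet integral is at least $(1-\varrho^2)^{1/2}$ times the Euclidean one, and the area element is at most $(1-\varrho^2)^{-3/2}$ times the Euclidean one. By Payne and Weinberger \cite{pw}, a convex plane domain of diameter $d$ has first positive Neumann eigenvalue at least $\pi^2/d^2$. So the positive invariant eigenvalues are at least $(1-\varrho^2)^2\pi^2/4\varrho^2>10$, and iii) follows from Theorem \ref{spec}.
\end{proof}

\subsection{Integral estimates.}
We write $f'=f-\int f$ for the part of a function $f$ with mean zero.

\begin{lemma}\label{L2}
$\|e_0'\|\le0.74$, \ $\|e_1'\|\le3.4$ and $\|e_2'\|\le35.2$.
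\end{lemma}

\begin{proof}
By \eqref{ladder}, the Cauchy--Schwarz inequality and \eqref{rec},
\[
|De_k|^2\le2e_k\big(2(\lambda+k^2)e_k-\Delta e_k\big).
\]
Integration gives $3\|De_k\|^2\le4(\lambda+k^2)\|e_k\|^2$. By Lemma \ref{gaps} iii),
\[
14.7\,\|e_k'\|^2\le\tfrac43(\lambda+k^2)\big(\|e_k'\|^2+Q_k(\lambda)^2\big),
\]
and the three bounds follow.
\end{proof}

Put $m_k=\int\beta e_k=Q_k(\lambda)+\langle\beta-1,e_k'\rangle$. Lemmas \ref{Bbounds} and \ref{L2} give
\begin{equation}\label{mk}
m_1\le4.13,\qquad m_2\le25.35,\qquad m_1-m_2/8.24\ge0.481 .
\end{equation}
The next inequality will determine the sign of the second variation.

\begin{lemma}\label{Theta}
The function $\Theta=0.76\,e_2-0.03935\,e_3-2e_1-\lambda e_0'$ satisfies $\int\beta\,\Theta\ge1.4$.
\end{lemma}

\begin{proof}
Let $\omega\in\HH$ and $Y=\omega\bar DU$. The components of $\omega DU$ are odd, hence orthogonal to the holomorphic quadratic differentials. So $\omega DU=D\eta+D^2f$, where $\eta\in\HH^3$ and $f$ is a $\C^3$-valued function. Applying $-\bar D$ twice, we get
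\[
\lambda\,\omega U=2\eta+D(\Delta+2)f,\qquad-\lambda Y=\Delta(\Delta+2)f .
\]
The decompositions of $\omega DU$ and $\omega U$ are orthogonal, and $\eta$ cancels in the combination
\[
\lambda^2\|\omega U\|^2-2\|\omega DU\|^2=\langle\Delta^2(\Delta+2)f,f\rangle=\lambda^2\langle(\Delta+2)^{-1}Y,Y\rangle .
\]
The function $Y$ is odd, $\|Y\|^2=\int|\omega|^2e_1$ and $\langle\Delta Y,Y\rangle=\int|\omega|^2e_2$. By convexity, $1/(\xi+2)\ge(22.06-\xi)/123$ on the odd spectrum. Summing over an orthonormal basis of $\HH$, we obtain
\[
\int B\,\Xi\ge0,\qquad\text{where }\ \Xi=e_0-0.315\,e_1+e_2/123 .
\]
Since $\int\Xi<-0.027$, this shows that $\int b\,\Xi\ge0.027$.

Now \eqref{rec} allows us to write $\Theta=\lambda+c\,\Xi+(\Delta-23.08)\psi$, with
\[
c=22.73\ldots,\qquad\psi=0.03935\,e_2-(0.866\ldots)\,e_1+(2.554\ldots)\,e_0 .
\]
Lemma \ref{L2} gives $\|\psi'\|\le6.23$. The function $b$ is invariant, so the last assertion of Theorem \ref{small} applies, and
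\[
\int b\,\Theta\ge22.73\cdot0.027-0.0231\cdot6.23>0.469 .
\]
Moreover $\int\Theta>0.679$. Dropping the term in $e_2$ and using $|b|\le0.13$,
\[
\int b^2\Theta\ge-0.03935\cdot0.13^2\int e_3-2\lambda\|b\|^2-0.13\,\|b\|\big(2\|e_1'\|+\lambda\|e_0'\|\big)>-0.208 .
\]
Therefore $\int B^2\Theta\ge1.409$. Since $\|B\|^2\le1.00152$, the lemma follows.
\end{proof}

\section{Harmonic maps and local maximality}

We use the coordinates of Wolf \cite{wolf}. Each marked hyperbolic surface is the target of a unique harmonic diffeomorphism from $\B$ compatible with the marking. Taking its Hopf differential $\phi$ defines a homeomorphism from Teichm\"uller space onto the space of holomorphic quadratic differentials of $\B$. We denote the surface by $\Sigma_\phi$. If $\vartheta$ is a local unit $(1,0)$-form on $\B$, the metric of $\Sigma_\phi$ pulls back to $H|\vartheta+\mu\bar\vartheta|^2$, with area element $j\,dA$, where
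\begin{equation}\label{bochner}
\mu=\bar\phi/H,\qquad j=H-|\phi|^2/H,\qquad\Delta\log H=2(1-j).
\end{equation}
This metric is even, so $\B$ and $\Sigma_\phi$ have the same hyperelliptic involution.

Put $\delta=\|\phi\|$ and $k=1.94\,\delta$, so that $|\phi|\le k$. The maximum principle applied to \eqref{bochner} gives
\begin{equation}\label{H}
1\le H\le1+k^2,\qquad|\mu|\le k,\qquad|j-1|\le k^2 .
\end{equation}
Let $v=2(\Delta+2)^{-1}|\phi|^2$. Then
\[
\tfrac12(\Delta+2)(v-\log H)=|\phi|^2(1-1/H)+(H-1-\log H)\in[0,\tfrac32k^4],
\]
so $0\le v-\log H\le\frac32k^4$. It follows that
\begin{equation}\label{H2}
\big|\,j-1+|\phi|^2-v\,\big|\le\tfrac32k^4,\qquad|1/H-1+v|\le2k^4 .
\end{equation}

\begin{theorem}\label{local}
If $0<\|\phi\|\le0.042$, then $\lambda_1^+(\Sigma_\phi)<\lambda$.
\end{theorem}

\begin{proof}
Write $\phi=\sum(s_l+it_l)\phi_l$ with $s,t\in\R^3$. A dot denotes the complex bilinear product of $\C^3$. Our test map is
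\[
W=U+V,\qquad V=-3\Delta^{-1}Z,\qquad Z=\re(\bar\phi\,D^2U)=\re D(\bar\phi\,DU).
\]
It is even and has mean zero on $\B$. By the variational characterization of $\lambda_1^+$, it suffices to show that
\[
\Q=\int\frac{|DW-\bar\mu\bar DW|^2}{1-|\mu|^2}-\lambda\int j|W|^2+\lambda\Big|\int jW\Big|^2
\]
is negative. Put $N=DV-\bar\mu\bar DU$ and $N_0=DV-\phi\bar DU$. Then
\[
DW-\bar\mu\bar DW=(1-|\mu|^2)DU+N-\bar\mu\bar N .
\]
Expanding and using $\Delta U=\lambda U$, we obtain the exact formula
\begin{multline}\label{Q}
\Q=2\|N\|^2-\|DV\|^2-\lambda\|V\|^2-2\re\int\mu\,DU\cdot DU+\int\frac{2|\mu|^2|N|^2}{1-|\mu|^2}\\
-2\re\int\frac{\bar\phi}j\,N\cdot N-\lambda\int(j-1)|W|^2+\lambda\Big|\int(j-1)W\Big|^2 .
\end{multline}
The integral $\int\bar\phi\,DU\cdot DU$ vanishes, because it is $A_4$-invariant and linear in $\bar\phi$. We write $\Q=\Q_2+\Q_3+\Q_4$, where
\begin{align*}
\Q_2&=2\|N_0\|^2-\|DV\|^2-\lambda\|V\|^2+\lambda\int(|\phi|^2-v)\,e_0,\\
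\Q_3&=-2\re\int\bar\phi\,N_0\cdot N_0+2\re\int v\,\bar\phi\,DU\cdot DU+2\lambda\int(|\phi|^2-v)\,U\cdot V
\end{align*}
are the quadratic and cubic parts and $\Q_4$ is the remainder.

\vspace{.2cm}

{\bf Claim 1.} {\it We have $\|Z\|^2=\frac12m_2\delta^2$ and $\langle\Delta Z,Z\rangle=\frac12m_3\delta^2$. The projection of $Z$ to the first eigenspace has squared norm $n=n_0|s|^2$, for a constant $n_0\in[3.45,12.7]$.}

\vspace{.1cm}

Let $Y=\bar\phi D^2U$. By \eqref{schur}, $\|Y\|^2=m_2\delta^2$ and $\langle\Delta Y,Y\rangle=\|DY\|^2=m_3\delta^2$. The integrals $\int Y\cdot Y$ and $\int Y\cdot\Delta Y$ are $A_4$-invariant and depend linearly on $\bar\phi^2$; for the second one, note that $2\bar\phi\,\bar D\bar\phi=\bar D(\bar\phi^2)$. The $A_4$-average of $\phi^2$ is zero by \eqref{conic}, so both integrals vanish. This proves the two formulas.

If $s=0$, then $\iota$ changes the signs of both $\phi$ and $U$. So it preserves $Z$, which is then orthogonal to the first eigenspace. Hence $n$ depends only on $s$, and $A_4$-invariance gives $n=n_0|s|^2$ with $n_0\le m_2/2\le12.7$.

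Since $\im Y$ is the function $Z$ of $i\phi$, the projection of $Y$ has squared norm $n_0\delta^2$. The components of $\bar\phi DU\in\A_{-1}$ are even, hence orthogonal to $\ker D=\overline\HH$. With Lemma \ref{gaps} i) this gives
\[
m_1\delta^2=\|\bar\phi DU\|^2=\langle\Delta^{-1}Y,Y\rangle\le\frac{m_2\delta^2}{8.24}+\Big(\frac1\lambda-\frac1{8.24}\Big)n_0\delta^2 ,
\]
and $n_0\ge3.45$ follows from \eqref{mk}. This proves the claim.

\vspace{.1cm}

Integration by parts gives $\|DV\|^2=9\langle\Delta^{-1}Z,Z\rangle$ and $\|N_0\|^2=3\langle\Delta^{-1}Z,Z\rangle+m_1\delta^2$. Separating the first eigenspace from the rest of the even spectrum, we deduce from Claim 1 and \eqref{mk} that
\begin{equation}\label{norms}
\begin{gathered}
\|DV\|^2\le13.85\,\delta^2+1.26\,n,\qquad\|N_0\|^2\le8.75\,\delta^2+0.42\,n,\\
\|V\|^2\le1.69\,\delta^2+0.48\,n .
\end{gathered}
\end{equation}

\vspace{.1cm}

{\bf Claim 2.} {\it $\Q_2\le-1.37\,\delta^2-1.9\,n$.}

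\vspace{.1cm}

With $g(\xi)=3/\xi+9\lambda/\xi^2$, the formulas above and \eqref{schur} give
\[
\Q_2=-\langle g(\Delta)Z,Z\rangle+\delta^2\int\beta\,(2e_1+\lambda e_0')-2\lambda\delta^2\langle\beta-1,(\Delta+2)^{-1}e_0'\rangle .
\]
The last term is at most $2\lambda\cdot0.0831\cdot0.74\,\delta^2/16.7<0.03\,\delta^2$. The function $g$ is convex. Comparing it with its chord over $[8.25,14.7]$, we see that $g(\xi)\ge1.52-0.0787\,\xi$ on the positive even spectrum. At $\xi=\lambda$ the difference exceeds $1.9$. By Claim 1,
\[
\langle g(\Delta)Z,Z\rangle\ge(0.76\,m_2-0.03935\,m_3)\,\delta^2+1.9\,n ,
\]
and the claim follows from Lemma \ref{Theta}.

\vspace{.2cm}

{\bf Claim 3.} {\it $|\Q_3|\le(93+2.7\,n_0)\,|s|\,\delta^2$.}

\vspace{.1cm}

Each of the three terms of $\Q_3$ is a cubic form in $(s,t)$ which is invariant under $A_4$ and under $t\mapsto-t$. Such a form can be written as
\[
3\sqrt3\,c\,s_1s_2s_3+\sqrt3\,\tilde c\,(s_1t_2t_3+t_1s_2t_3+t_1t_2s_3),
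\]
and its modulus is at most $\max(|c|,|\tilde c|)\,|s|\,\delta^2$. Let $C(\theta)$ be its value at $s=\mathbf e\sin\theta$, $t=\mathbf e\cos\theta$, where $\mathbf e=(1,1,1)/\sqrt3$. Then $C(\theta)=c\sin^3\theta+\tilde c\sin\theta\cos^2\theta$, so
\[
c=C(\pi/2),\qquad\tilde c=\tfrac83\,C(\pi/6)-\tfrac13\,C(\pi/2).
\]
At these points $\|\phi\|=1$, and $\phi$ is a complex multiple of a real combination of the $\phi_l$. By \eqref{conic} and Lemma \ref{Bbounds}, $|\phi|^2\le\frac32\beta\le1.878$. Hence $|\phi|\le1.371$ and $\||\phi|^2-1\|^2\le0.878$.

For the first term, \eqref{norms} gives $|C(\theta)|\le2.742\,(8.75+0.42\,n_0\sin^2\theta)$. Thus $|c|$ and $|\tilde c|$ are at most $72+1.16\,n_0$.

For the other two terms, $|\phi|^2$ and $v$ do not depend on $\theta$. So $C(\theta)$ is linear in $(\cos\theta,\sin\theta)$, and $\tilde c=c$. In the second term we may replace $v$ by $v-1$, which gives
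\[
|c|\le2.742\,\|v-1\|\,\|e_1\|\le2.742\cdot\frac{2\sqrt{0.878}}{\lambda+2}\cdot5.13<4.6 .
\]
In the third term, $f=|\phi|^2-v$ satisfies $|f|\le1.878$ and $\|f\|^2\le0.878$. Therefore $\int f^2e_0\le\|f\|^2+1.878\,\|f\|\,\|e_0'\|\le2.181$, and
\[
|c|\le2\lambda\sqrt{2.181\,(1.69+0.48\,n_0)}\le15.7+1.5\,n_0 .
\]
The sum of the three bounds proves the claim.

\vspace{.2cm}

{\bf Claim 4.} {\it $\Q_4\le0.55\,\delta^2+0.03\,n$.}

\vspace{.1cm}

We have $k\le0.0815$, and \eqref{norms} gives $\|V\|\le0.118$. From $N=N_0/H+(1-1/H)DV$ and the Cauchy--Schwarz inequality,
\[
|N|^2\le|N_0|^2+\frac{H-1}{H+1}|DV|^2\le|N_0|^2+\frac{k^2}2|DV|^2 .
\]
In particular, $\|N\|^2\le8.85\,\delta^2+0.42\,n\le14.2\,\delta^2$. Also $\|N-N_0\|\le k^2\sqrt{m_1}\,\delta$. Using \eqref{H} and \eqref{H2}, we bound from above what each term of \eqref{Q} contributes to $\Q_4$:
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|l}
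\text{Term}&\text{Contribution}\\ \hline
2\|N\|^2&k^2\|DV\|^2\\
-2\re\int\mu\,DU\cdot DU&4\lambda k^5\\
\int2|\mu|^2|N|^2/(1-|\mu|^2)&2k^2\|N\|^2/(1-k^2)\\
-2\re\int\bar\phi\,N\cdot N/j&60\,k^3\delta^2\\
-\lambda\int(j-1)|W|^2&\frac32\lambda k^4(1+2\|V\|)+\lambda k^2\|V\|^2\\
\lambda|\int(j-1)W|^2&\lambda k^4\big(1/\sqrt3+\|V\|\big)^2
\end{array}
\]
The fourth entry comes from $2k\big(\frac{k^2}{1-k^2}\|N\|^2+\|N-N_0\|\,\|N+N_0\|\big)$, and the last one from Bessel's inequality. By \eqref{norms}, the sum is at most $k^2(82\,\delta^2+4n)$, which proves the claim.

\vspace{.2cm}

Since $\delta\le0.042$, Claims 2, 3 and 4 give
\[
\Q\le-0.82\,\delta^2+(3.91+0.114\,n_0)\,|s|\,\delta-1.87\,n_0|s|^2 .
\]
This quadratic form in $(\delta,|s|)$ is negative definite if $(3.91+0.114\,n_0)^2<6.13\,n_0$. The inequality holds at $n_0=3.45$ and at $n_0=12.7$, hence between them by convexity. So $\Q<0$, and the theorem is proved.
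\end{proof}

\section{The global maximum}

\begin{proof}[\bf Proof of Theorem \ref{even}]
Suppose that $\lambda_1^+(\Sigma)\ge\lambda_1(\B)$. Then \eqref{hyp} holds, and Theorem \ref{periods} provides a path from $\B$ to $\Sigma$. We show that no surface $\Sigma_\phi$ on this path has $\delta=\|\phi\|=0.042$.

Assume the contrary, and let $\omega\in\HH(\B)$. The holomorphic form of $\Sigma_\phi$ in the class $\omega+T\omega$ has $(1,0)$-part $\omega+Df$ and $(0,1)$-part $T\omega+\bar Df$ on $\B$, for some function $f$. Being of type $(1,0)$ on $\Sigma_\phi$ means that
\[
T\omega+\bar Df=\mu\,(\omega+Df).
\]
The two terms on the left are orthogonal, and $\|Df\|=\|\bar Df\|$. Hence $\|Df\|\le\|\mu\omega\|/(1-k)$. Multiplying by $\omega$ and integrating, we get
\begin{equation}\label{beltrami}
\Big|\int\mu\,\omega^2\Big|\le\|\omega\|\,\|T\omega\|+\frac1{1-k}\int|\mu|^2|\omega|^2 .
\end{equation}

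By Takagi's factorization of complex symmetric matrices, $\phi=\omega_1^2+\omega_2^2$ with $\omega_1$ orthogonal to $\omega_2$. From \eqref{schur} and Lemma \ref{Bbounds},
\[
\|\omega_1\|^4+\|\omega_2\|^4=\|\phi\|_*^2\le\tfrac34\delta^2,\qquad
|\omega_1|^2+|\omega_2|^2\le2B\|\phi\|_*=\sqrt{3\beta}\,\delta\le k .
\]
We add \eqref{beltrami} for $\omega_1$ and $\omega_2$, and use $|\mu|^2\le|\phi|^2/H=\mu\phi$. This gives
\[
\frac{1-2k}{1-k}\,\frac{\delta^2}{1+k^2}\le\frac{1-2k}{1-k}\int\frac{|\phi|^2}H\le0.043\,\frac{\sqrt3}2\,\delta<0.0373\,\delta .
\]
For $\delta=0.042$ the left-hand side exceeds $0.038\,\delta$, a contradiction.

The path starts at $\phi=0$, so by continuity $\Sigma=\Sigma_\phi$ with $\|\phi\|<0.042$. Theorem \ref{local} now forces $\phi=0$, that is, $\Sigma=\B$. We saw in Section 4 that $\lambda_1^+(\B)=\lambda_1(\B)$, and this completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
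In genus two the result follows from Theorem \ref{even}, because $\lambda_1\le\lambda_1^+$. If $\gamma\ge3$, the area is $4\pi(\gamma-1)$, and \eqref{yy} gives
\[
\lambda_1(\Sigma)\le\frac{\gamma+3}{\gamma-1}\le3<\lambda_1(\B).\qedhere
\]
\end{proof}

\begin{remark}
Uniqueness depends on the curvature being constant. Among all metrics of genus two, the maximum $16\pi$ of the normalized first eigenvalue is also attained in conformal classes other than that of $\B$, see \cite{ns}.
\end{remark}

\vspace{.1cm}

We finish with two questions in genus three, which our arguments do not settle.

\vspace{.1cm}

a) {\it Does the Klein quartic maximize $\lambda_1$ among hyperbolic surfaces of genus three?}

Its first eigenvalue is approximately $2.6779$, and \cite{kmp} gives the upper bound $2.6785$. To follow the proof above, one would need a substitute for Lemma \ref{identity} for plane quartics.

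\vspace{.1cm}

b) {\it Does the minimal immersion of the Klein quartic into $S^7$ constructed by Ros \cite{ros} maximize the normalized first eigenvalue among all metrics of genus three?}

\end{document}
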